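\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Berry's Cancellation for the Variance of Betti Numbers of Random Spherical Harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gass, Marinucci, Peccati, Pistolato and Stecconi proved that the second Wiener chaos of the Betti numbers and Lipschitz--Killing curvatures of uniform random spherical harmonics vanishes at every level. We show that, on the two-sphere, the variance itself drops. At every non-zero level, and in wavelength units, each of these functionals equals a multiple of the sample trispectrum up to an error of variance $O(\ell^2)$, where $\ell$ is the degree. Its variance is therefore $(\sigma^2+o(1))\ell^2\log\ell$, against $(\sigma'^2+o(1))\ell^3$ in the Gaussian model, and central limit theorems hold whenever the constants are non-zero. For the number of nodal domains we prove the variance bound $\ell^{9/4}(\log \ell)^C$. The best earlier exponent, obtained for the planar model, was $7/2$; the conjectured one is $2$.

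\smallskip\noindent
AMS subject classification (2020 MSC): 60G60, 60F05, 33C55, 60K35.

\noindent
Keywords: Random Waves, Nodal Domains, Betti Numbers, Wiener Chaos, Berry's Cancellation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Cancellation of Variances}

\subsection{Background and Motivations}

Let $f$ be a Gaussian spherical harmonic of degree $\ell$, and measure lengths in units of the wavelength. At a generic level, a local functional of the excursion set of $f$ has variance of order $\ell^3$, and this variance comes from the second Wiener chaos \cite{MW,CM}. At level zero that chaos disappears, and the variance of the nodal length is only of order $\ell^2\log\ell$ \cite{Be,Wi,MRW}. This is \emph{Berry's cancellation}.

Gass, Marinucci, Peccati, Pistolato and Stecconi \cite{G} recently studied \emph{uniform} random waves, whose $L^2$ norm is fixed. Their first main theorem implies that the first two chaoses of uniform spherical harmonics vanish at every level, even for non-local functionals such as Betti numbers. They call this cancellation \emph{static}, and it gives no upper bound on the variance. For the excursion area they also find the variance of the fourth chaos, and hence a lower bound. Full variance asymptotics, limit theorems and correlations across levels are left open there.

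For Betti numbers, the order of the variance was unknown in the Gaussian model as well. Bogomolny and Schmit \cite{BS} predicted the order $\ell^2$ for the number of nodal domains. Nazarov and Sodin proved exponential concentration \cite{NS1} and a lower bound by a small power of $\ell$ \cite{NS3}. For the planar random wave in a box of side $\ell$, Beliaev, McAuley and Muirhead proved a lower bound $c\ell^3$ at non-zero levels where the mean has non-zero derivative \cite{BMM1}. They also proved the upper bound $C\ell^{7/2}$ at all levels \cite{BMM2}, which is the best we know of. Central limit theorems are available for integrable covariances (see \cite{Mc}) and for the discrete Gaussian free field \cite{MM}, but these do not cover random waves.

Informally, we prove the following.
\begin{itemize}
\item[--] At every non-zero level, the Betti numbers and Lipschitz--Killing curvatures are linear combinations of two explicit polynomials of the field, up to an error of variance $O(\ell^2)$. This gives variance asymptotics, joint central limit theorems and full correlation across levels, in both models. See Theorem \ref{A} and Corollary \ref{cor}.
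\item[--] The number of nodal domains has variance at most $\ell^{9/4}(\log\ell)^C$. See Theorem \ref{B}.
\item[--] A disc of radius $r$ is crossed by at most $r^{3/4}(\log \ell)^C$ disjoint nodal arcs. See Theorem \ref{C}.
\end{itemize}

Several ideas are borrowed. The stability of level curves, its combination with Gaussian concentration, and the integral-geometric localization come from \cite{NS1,NS2}. Chaos expansions of a semi-localized cluster count appear in \cite{MM}. Our only percolation input is the phase transition proved in \cite{MRV}. We upgrade it by a sprinkling and capacity argument in the spirit of \cite{MS,Mu}; polynomial bounds were obtained in \cite{Mu,MuW}. The use of tortuosity in Section \ref{s:tort} recalls \cite{AB}.

\subsection{Plan of the paper}

Section \ref{s:main} states the results. Section \ref{s:key} estimates the variance of an average of local quantities, and Section \ref{s:loc} writes the Betti numbers as sums of such averages. The main results are proved in Sections \ref{s:I} and \ref{s:II}. The Appendix contains the estimates on Wigner matrices.

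\subsection{Notations}

The degree $\ell$ is always assumed large. Constants $c,C>0$ may change from line to line. They may depend on the level $u$, but not on $\ell$ or on the scales $r,M,a$. We write $H_q$ for the Hermite polynomials, $\varphi$ for the standard Gaussian density, and $F[q]$ for the projection of $F$ on the $q$th Wiener chaos. The $C^k$ norm is the supremum of $|f|+\dots+|\nabla^kf|$.

\section{Setting, Terminology, and Main Results}\label{s:main}

\subsection{The two models}

Let $\Sp$ be the two-sphere of radius $\sqrt{\ell(\ell+1)}$, let $A=4\pi\ell(\ell+1)$ be its area, and put $N=2\ell+1$. Let $y:\Sp\to\R^N$ be the vector of real spherical harmonics of degree $\ell$, normalized by $|y|=1$. For $v\in\R^N$ put $f_v=\langle v,y\rangle$, so that $\Delta f_v=-f_v$. We study $f=f_\gamma$ under two laws:
\begin{itemize}
\item[--] under $\Pp$, the vector $\gamma$ is standard Gaussian;
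\item[--] under $\widehat\Pp$, the vector $\gamma$ is uniform on the sphere of radius $\sqrt N$.
\end{itemize}
Under $\widehat\Pp$, and after rescaling $\Sp$ to the unit sphere, $f/\sqrt{4\pi}$ is the uniform random spherical harmonic of \cite{G}.

Given a level $u$, the letter $\F$ denotes one of six functionals:
\begin{itemize}
\item[--] the area, the Euler characteristic $\chi$, or a Betti number $b_0$ or $b_1$ of $\{f\ge u\}$;
\item[--] the length of $\{f=u\}$, or its number $\mathcal N$ of components.
\end{itemize}
We also set $h_q=\int_\Sp H_q(f)\,dx$. The variable $h_2=\frac AN(|\gamma|^2-N)$ vanishes under $\widehat\Pp$, and $h_4$ is the \emph{sample trispectrum}.

\subsection{Main results, I: non-zero levels}

\begin{mainthm}\label{A}
Fix $u\neq0$ and any of the six functionals $\F$. There are convergent real sequences $\kappa_\ell\to\kappa$ and $\tau_\ell\to\tau$ such that
\begin{align}
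\widehat\E\big(\F-\widehat\E\F-\kappa_\ell h_4\big)^2&\le C\ell^2,\label{eA1}\\
\E\big(\F-\E\F-\tau_\ell h_2-\kappa_\ell h_4\big)^2&\le C\ell^2.\label{eA2}
\end{align}
For the area and the length, this also holds at $u=0$.
\end{mainthm}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{A}, and with $Z$ standard Gaussian,
\begin{align*}
\widehat\Var\,\F&=(576\kappa^2+o(1))\,\ell^2\log\ell,
&\frac{\F-\widehat\E\F}{24\,\ell\sqrt{\log\ell}}&\Longrightarrow\kappa Z\quad\text{under }\widehat\Pp,\\
\Var\F&=(16\pi^2\tau^2+o(1))\,\ell^3,
&\frac{\F-\E\F}{4\pi\ell^{3/2}}&\Longrightarrow\tau Z\quad\text{under }\Pp.
\end{align*}
In each line the convergence holds jointly over finitely many functionals and levels, with the same $Z$.
\end{corollary}

The next statement shows that these orders are attained.

\begin{proposition}\label{const}
For the area, the length and $\chi$, the constant $\kappa$ equals respectively
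\[
\frac{u^3-3u}{24}\,\varphi(u),\qquad \frac{\sqrt\pi\,(2u^4-8u^2-1)}{96}\,\varphi(u),\qquad \frac{u^5-6u^3-u}{96\pi}\,\varphi(u),
\]
and $\tau_\chi=(u^3-u)\varphi(u)/(8\pi)$. Moreover $\kappa_{b_0}=\kappa_\chi+\kappa_{b_1}$ and $\kappa_{\mathcal N}=\kappa_\chi+2\kappa_{b_1}$, the same relations hold for $\tau$, and $|\kappa_{b_1}|+|\tau_{b_1}|=o(\varphi(u))$ as $u\to+\infty$.
\end{proposition}

\begin{remark}
Thus, for all large $u$, the number of components has variance of exact order $\ell^2\log\ell$ in the uniform model and $\ell^3$ in the Gaussian model, and it is asymptotically normal in both. Whenever $u\ne0$ and $u^2\neq3+\sqrt{10}$, at least one of $b_0,b_1$ has uniform variance of exact order $\ell^2\log\ell$. We do not determine the zeros of $\kappa_{b_0}$ and $\tau_{b_0}$. For the length, the formula for $\kappa$ agrees with the Gaussian computations of \cite{MRW,MR}.
\end{remark}

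\subsection{Main results, II: the nodal level}

At $u=0$ the functionals have the same distribution in the two models, and $\mathcal N+1$ is the number of nodal domains.

\begin{mainthm}\label{B}
Let $u=0$ and $\F\in\{\mathcal N,b_0,b_1\}$. Then $\Var\F\le \ell^{9/4}(\log\ell)^C$.
\end{mainthm}

The geometric input is the following bound. An event is called \emph{overwhelming} if its complement has probability $O(\ell^{-K})$ for every $K$. Arcs are called disjoint if they share at most endpoints. Let $X(r)$ be the largest number of disjoint arcs of $\{f=0\}$ that lie in a common ball of radius $2r$ and each have endpoints at distance at least $r$.

\begin{mainthm}\label{C}
With overwhelming probability, $X(r)\le r^{3/4}(\log\ell)^C$ for all $1\le r\le\ell^{9/10}$.
\end{mainthm}

\begin{remark}\label{r:short}
Theorem \ref{B} falls short of the Bogomolny--Schmit prediction by a factor $\ell^{1/4}$ and logarithms. Its proof shows that an exponent $\alpha\in[\frac12,1]$ in Theorem \ref{C} gives the exponent $\frac32+\alpha$ in Theorem \ref{B}. So $\alpha=\frac12$ would give the predicted upper bound up to logarithms. We have not been able to prove this.
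\end{remark}

\section{The variance of a local average: a key estimate}\label{s:key}

The group $SO(3)$ acts irreducibly on $\R^N$ through $y(gx)=g\,y(x)$. Let $o$ be the north pole. Let $(e_m)_{|m|\le\ell}$ be the usual basis of $\mathbb C^N$ that diagonalizes the rotations about $o$, with $e_0=y(o)$ and $\bar e_m=(-1)^me_{-m}$. Let $E_M$ be the set of real vectors in the span of $(e_m)_{|m|\le M}$, and let $P_M$ be the orthogonal projection on $E_M$. The basis identifies the spaces $E_M$ for different $\ell$.

For a function $\phi$ on $E_M$ define
\[
I(\phi)=A\int_{SO(3)}\phi(P_Mg^{-1}\gamma)\,dg ,
\]
where $dg$ is the Haar probability measure. The norms $\|\phi\|_p$ refer to the standard Gaussian measure on $E_M$.

Averaging $\phi$ over the rotations about $o$ does not change $I(\phi)$ and does not increase these norms. Write the averaged function as $\sum_q\langle k_q,:\!z^{\otimes q}\!:\rangle$ with symmetric tensors $k_q$, so that $\sum_q q!\,|k_q|^2\le\|\phi\|_2^2$. The entries of $k_q$ vanish unless $m_1+\dots+m_q=0$. Hence
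\begin{equation}\label{l1}
\sum_{m_1,\dots,m_q}|k_q(m_1,\dots,m_q)|\le C_qM^{(q-1)/2}\|\phi\|_2 .
\end{equation}
With $w=\sum_{|m|\le M}i^me_m$, we define the real numbers
\[
\tau(\phi)=\operatorname{tr}k_2=k_2(w,\bar w),\qquad \kappa(\phi)=k_4(w,w,\bar w,\bar w).
\]
They do not change if $M$ is increased, and $\kappa(H_4(z_0))=1$. Each is the integral of $\phi$ against a polynomial of degree at most four. By \eqref{l1} and hypercontractivity,
\begin{equation}\label{kb}
|\tau(\phi)|+|\kappa(\phi)|\le C_pM^{3/2}\|\phi\|_p\qquad\text{for every }p>1.
\end{equation}

\subsection{The Gaussian law}

\begin{proposition}\label{key}
Let $1\le M\le\ell$ and $\phi\in L^2(E_M)$. Then:
\begin{enumerate}
\item[(i)] $I(\phi)[1]=0$ and $I(\phi)[2]=\tau(\phi)h_2$;
\item[(ii)] $\Var I(\phi)\le C\ell^3M\|\phi\|_2^2$;
\item[(iii)] $\sum_{q\ge3}\Var I(\phi)[q]=576\,\kappa(\phi)^2\ell^2\log_+(\ell/M^2)+O(\ell^2M^3\|\phi\|_2^2)$.
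\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of $I(\phi)[q]$ is $A\bar k_q$, where $\bar k_q$ is the orthogonal projection of $k_q$ on the $SO(3)$-invariant tensors. Schur's lemma gives (i). It also gives $\int gP_Mg^{-1}dg=\frac{2M+1}N\mathrm{Id}$. Letting $P_M$ act on the first factor only, we deduce that $|P_M\bar k_q|^2=\frac{2M+1}N|\bar k_q|^2$. Since $|\bar k_q|^2=\langle k_q,P_M\bar k_q\rangle$, it follows that $|\bar k_q|^2\le\frac{2M+1}N|k_q|^2$. This proves (ii).

If $M>\sqrt\ell/3$, then (iii) follows from (ii) and \eqref{kb}. Assume $M\le\sqrt\ell/3$. In Euler angles,
\begin{equation}\label{var}
\Var I(\phi)[q]=\frac{A^2q!}2\int_0^\pi\langle k_q,d(\theta)^{\otimes q}k_q\rangle\sin\theta\,d\theta ,
\end{equation}
where $d=(d^\ell_{mm'}(\theta))_{|m|,|m'|\le M}$ is a block of the Wigner matrix. Put $D=\ell\sin\theta$. For decreasing $G\ge0$ we will use the bound $\int G(D)\sin\theta\,d\theta\le C\ell^{-2}\int G(D)D\,dD$.

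By Lemma \ref{wig}(a), $\|d\|\le\min(1,CMD^{-1/2})$, and every row and column of $d$ has squared norm at most $\min(1,CM/D)$. Because $k_q$ is supported on $\sum m_i=0$, only the diagonal of $d^*d$ contributes to $|(d\otimes\mathrm{Id})k_q|^2$, and likewise for $d^*$. We move one factor $d$ to each side of the scalar product and bound the other $q-2$ factors in norm. This gives
\[
|\langle k_q,d^{\otimes q}k_q\rangle|\le\min(1,CM/D)\,\min(1,CMD^{-1/2})^{q-2}\,|k_q|^2 .
\]
So the range $D\le4M^2$ for all $q\ge3$, and the range $D>4M^2$ for all $q\ge5$, together contribute $O(\ell^2M^3\|\phi\|_2^2)$ to \eqref{var}.

It remains to treat $q\in\{3,4\}$ and $D>4M^2$. By Lemma \ref{wig}(b), the entries of $d$ differ by $O(M^2D^{-3/2})$ from those of
\[
d_0=(2\pi D)^{-1/2}\big(e^{i\vartheta}ww^*+e^{-i\vartheta}\bar w\bar w^*\big),\qquad\vartheta=(\ell+\tfrac12)\theta-\tfrac\pi4 .
\]
By \eqref{l1}, replacing $d$ with $d_0$ changes the integral in \eqref{var} by at most
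\[
CM^{q-1}\|\phi\|_2^2\,\ell^{-2}\int_{4M^2}^\infty M^2D^{-q/2}\,dD\le CM^3\ell^{-2}\|\phi\|_2^2 .
\]
Now expand $d_0^{\otimes q}$. For $j\neq0$, an integration by parts gives $\int_{D>4M^2}D^{-q/2}e^{ij\vartheta}\sin\theta\,d\theta=O(\ell^{-2})$. By \eqref{l1}, the oscillating terms are therefore absorbed in the same error. A non-oscillating term occurs only for $q=4$, and it equals $6(2\pi D)^{-2}\kappa(\phi)^2$. Finally, $\frac12\int_{D>4M^2}d\theta/\sin\theta=\log(\ell/M^2)+O(1)$, which gives (iii).
\end{proof}

\subsection{Passing to the uniform law}

\begin{proposition}\label{unif}
Let $1\le M\le\ell^{1/10}$ and $\phi\in L^{5/2}(E_M)$. Under both $\Pp$ and $\widehat\Pp$, the variable
\[
I(\phi)-A\,k_0-\tau(\phi)h_2-\kappa(\phi)h_4
\]
has $L^2$ norm at most $CM^C\ell\,\|\phi\|_{5/2}$.
\end{proposition}

\begin{proof}
The variable equals $I(\phi')$, where $\phi'$ is $\phi$ minus its chaoses of orders $0,1,2$ and minus $\kappa(\phi)H_4(z_0)$. By \eqref{kb} and hypercontractivity, $\|\phi'\|_{5/2}\le CM^{3/2}\|\phi\|_{5/2}$. We may thus assume that $\phi$ is orthogonal to all polynomials of degree at most two, that $\kappa(\phi)=0$, and that $\|\phi\|_{5/2}=1$. The Gaussian claim is then Proposition \ref{key}(iii).

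Put $z=P_M\gamma$ and $z'=P_Mg^{-1}\gamma$. Under either law, the second moment of $I(\phi)$ is $A^2$ times the average over $g$ of the expectation of $\phi(z)\phi(z')$. It therefore suffices to prove that
\begin{equation}\label{cmp}
\int\big(\widehat\E-\E\big)[\phi(z)\phi(z')]\,dg=O(M^C\ell^{-2}).
\end{equation}

Consider $n\le N^{1/5}$ orthonormal coordinates of $\gamma$, and let $S$ be the sum of their squares. The ratio of their densities under $\widehat\Pp$ and $\Pp$ is (see \cite{DF})
\[
\varrho=\frac{\Gamma(N/2)}{(N/2)^{n/2}\,\Gamma((N-n)/2)}\Big(1-\frac SN\Big)_+^{(N-n-2)/2}e^{S/2}\le C .
\]
We expand $\log\varrho$ on $\{S\le N^{1/4}\}$ and use the Gaussian tail of $\sqrt S$ elsewhere. The result is
\begin{equation}\label{dens}
\Big\|\varrho-1+\frac{Q(S)}{4N}\Big\|_{L^5(\Pp)}\le\frac{Cn^4}{N^2},\qquad Q(S)=S^2-2(n+2)S+n(n+2).
\end{equation}

Let $\Sigma=P_MgP_M$ be the cross-covariance of $z$ and $z'$. By Lemma \ref{wig}(a), the set of $g$ with $\|\Sigma\|>\frac12$ has measure $O(M^4\ell^{-2})$. Its contribution to \eqref{cmp} is acceptable, by Cauchy--Schwarz and the bound $\varrho\le C$.

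For the other $g$, the pair $(z,z')$ is a linear image of $n=4M+2$ orthonormal coordinates, and $S$ is the quadratic form of its inverse covariance matrix. By \eqref{dens} and H\"older's inequality, the integrand of \eqref{cmp} equals
\[
-\frac{\Psi(\Sigma)}{4N}+O(M^C\ell^{-2}),\qquad\Psi(\Sigma)=\E[\phi(z)\phi(z')Q(S)].
\]
Regard $\Psi$ as a function on the matrices with $\|\Sigma\|\le\frac12$. Differentiating $Q(S)$ and the Gaussian density in $\Sigma$ produces polynomial factors of bounded degree. So, by H\"older's inequality again, the first two derivatives of $\Psi$ are $O(M^C)$.

Also $\Psi(0)=0$. Indeed, $z$ and $z'$ are then independent, and each monomial of $Q(S)$ has degree at most two in $z$ or in $z'$. Hence $\Psi(\Sigma)$ is a linear function of $\Sigma$ plus $O(M^C\|\Sigma\|^2)$. Schur orthogonality gives $\int\Sigma\,dg=0$ and $\int\|\Sigma\|^2dg\le(2M+1)^2/N$. The integral of $\Psi$ over $\{\|\Sigma\|\le\frac12\}$ is therefore $O(M^C/\ell)$, and \eqref{cmp} follows.
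\end{proof}

\section{Localizing the Betti numbers}\label{s:loc}

The estimates of this section hold under both laws, uniformly in $u$. For $B\subset\Sp$ put
\[
\gap_B(f)=\inf_B\,(|f-u|+|\nabla f|).
\]

\begin{lemma}\label{gap}
If $B$ is a ball of radius $r\ge1$, the probability that $\gap_B(f)\le\beta$ is at most $Cr^2\beta^{1/2}$.
\end{lemma}

\begin{proof}
We may take $r=1$ and $\beta<1$. By elliptic estimates, $\|f\|_{C^2(2B)}$ has a bounded second moment, so it exceeds $\beta^{-1/4}$ with probability $O(\beta^{1/2})$. If it does not, and if $\gap_B(f)\le\beta$, then $|f-u|+|\nabla f|\le2\beta$ on a disc of radius $\beta^{5/4}$. Since $(f(x),\nabla f(x))$ has a bounded density, the subset of $2B$ where this inequality holds has expected area $O(\beta^3)$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Polynomial approximation}

Let $T_1,T_2$ be infinitesimal rotations that move $o$ at unit speed in orthogonal directions. On $\R^N$ they have norm at most one, and they map $E_m$ into $E_{m+1}$. In the chart $(s,t)\mapsto e^{sT_1}e^{tT_2}o$, the Taylor polynomial of $f$ of degree $M$ is
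\[
p_M(s,t)=\sum_{i+j\le M}\frac{s^it^j}{i!\,j!}\,\langle\gamma,T_1^iT_2^je_0\rangle .
\]
It depends only on $P_M\gamma$.

Let $1\le r\le\ell^{0.95}$ and $100r\le M\le\ell$. On $B=B(o,4r)$ the chart is almost isometric, and $|s|,|t|\le5r$. The scalar products above have variance at most one, so the mean of $\|f-p_M\|_{C^1(B)}$ is at most $C\sum_{n\ge M}(10r)^n/n!\le Ce^{-M}$. By Lemma \ref{gap}, the event
\[
G_{r,M}=\big\{\gap_B(f)>e^{-M/4},\ \|f-p_M\|_{C^1(B)}\le e^{-M/2}\big\}
\]
therefore fails with probability at most $Ce^{-cM}$.

On $G_{r,M}$, put $f_t=f+t(p_M-f)$ for $t\in[0,1]$. The flow of $-(p_M-f)\nabla f_t/|\nabla f_t|^2$ preserves the equation $f_t=u$, and on that set its speed is at most $2e^{-M/4}$. So the flow carries every arc or closed curve of $\{f=u\}$ in $B(o,7r/2)$ to one of $\{p_M=u\}$, moving points by at most $2e^{-M/4}$. The reverse flow does the converse. Disjoint curves remain disjoint. We call this correspondence the \emph{matching}.

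\subsection{Decomposition by scales}

A regular closed level curve $\Gamma$ of diameter $o(\ell)$ bounds a unique small disc. We call $\Gamma$ \emph{positive} if the function exceeds $u$ just inside this disc, and \emph{negative} otherwise. The matching preserves signs.

Take a partition of unity $(\zeta_r)_{r=1,2,4,\dots}$ on $[0,\infty)$ by uniformly Lipschitz functions, with $\zeta_1$ supported in $[0,2]$ and $\zeta_r$ in $[r/2,2r]$ for $r\ge2$. Define
\[
\omega_r(\Gamma)=\zeta_r(\diam\Gamma)\,\frac{(r-\dist(o,\Gamma))_+}{\int_\Sp(r-\dist(x,\Gamma))_+\,dx}.
\]
This weight is at most $Cr^{-2}$, it vanishes unless $\Gamma\subset B(o,3r)$, and it is $C$-Lipschitz for the Hausdorff distance.

Let $\psi_r^\pm$ be the sum of $\omega_r(\Gamma)$ over the positive, respectively negative, level curves of $f$. Let $\phi^\pm_{r,M}$ be the same sum over the regular closed level curves of $p_M$. We regard $\psi_r^\pm$ as a function on $E_\ell=\R^N$, and $\phi_{r,M}^\pm$ as a function on $E_M$. By Harnack's theorem, $f$ has at most $C\ell^2$ such curves and $p_M$ has at most $CM^2$. Together with the matching, this gives
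\begin{equation}\label{approx}
0\le\psi_r^\pm\le C\ell^2,\qquad0\le\phi^\pm_{r,M}\le CM^2,\qquad|\psi^\pm_r-\phi^\pm_{r,M}|\le Ce^{-cM}\ \text{ on }G_{r,M}.
\end{equation}

By construction, $I(\psi_r^\pm)$ is the sum of $\zeta_r(\diam\Gamma)$ over the level curves of the given sign. Fix a dyadic $r_*\le\ell^{0.95}$, and let $L(r_*)\le C\ell^2$ be the number of level curves of diameter greater than $r_*$. With at most one exception, a component of $\{f\ge u\}$ whose boundary curves are all small has a positive outer boundary. Each small positive curve is the outer boundary of exactly one component. The same reasoning applies to $\{f\le u\}$, whose number of components is $b_1+O(1)$. Hence, almost surely,
\begin{equation}\label{dec}
b_0=\sum_{r\le r_*}I(\psi_r^+)+O(1+L(r_*)),\qquad b_1=\sum_{r\le r_*}I(\psi_r^-)+O(1+L(r_*)).
\end{equation}
Since $\chi=b_0-b_1+O(1)$ and $\mathcal N=b_0+b_1+O(1)$, it is enough to study $b_0$ and $b_1$.

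\section{Main Result I: Proofs}\label{s:I}

\subsection{Level curves are small at non-zero levels}

We use the following part of \cite[Theorem 1.7]{MRV}. Consider the planar Gaussian field with covariance $J_0(|x|)$, and fix $u,a>0$. Then the probability that its excursion set above $u$ crosses $[0,r]\times[0,ar]$ from left to right tends to zero as $r\to\infty$.

\begin{proposition}\label{arm}
Let $u>0$ and $1\le r\le\ell^{0.95}$. Under both laws, the probability that $\{f\ge u\}$ contains a path of diameter at least $r$ meeting $B(o,2r)$ is at most $C\exp(-r^c)$. The constants are uniform in $u\ge1$.
\end{proposition}

\begin{proof}
The uniformity follows from monotonicity in $u$. Under $\Pp$, the norm and the direction of $\gamma$ are independent, so the probability under $\widehat\Pp$ is at most the Gaussian one divided by $\Pp(|\gamma|^2\ge N)\ge c$. We may therefore work under $\Pp$.

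Let $\pi(r,u)$ be the probability that $\{f\ge u\}$ joins $B(o,r)$ to $\partial B(o,3r)$. We claim that, for $r\ge1$ and integers $k\geq 1$ with $60kr\le\ell$,
\begin{equation}\label{boot}
C_0k^2\pi(r,u-\epsilon)\le\tfrac12\quad\Longrightarrow\quad\pi(10kr,u)\le\exp(-c\epsilon^2\sqrt k).
\end{equation}

Cover $B(o,30kr)$ by $C_0k^2$ balls $B(x,r)$. Let $V$ be the set of $v$ such that $\{f_v\ge u-\epsilon\}$ joins none of these balls to the corresponding circle $\partial B(x,3r)$. By hypothesis, $\Pp(V)\ge\frac12$. Suppose that $v\in V$ and that $\{f_{v+h}\ge u\}$ contains a path from $B(o,10kr)$ to $\partial B(o,30kr)$. For each $1\le j\le k$, this path has a point $x_j$ with $f_v(x_j)<u-\epsilon$, within distance $4r$ of the circle of radius $10kr+(20j-10)r$.

Thus $f_h(x_j)>\epsilon$ and $|i-j|\le\dist(x_i,x_j)\le\ell$. Bernstein's bound $|P_\ell(\cos\theta)|\le(\ell\sin\theta)^{-1/2}$ for Legendre polynomials gives $|\langle y(x_i),y(x_j)\rangle|\le C|i-j|^{-1/2}$. Therefore
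\[
\epsilon k\le\Big\langle h,\sum_jy(x_j)\Big\rangle\le Ck^{3/4}|h| .
\]
So the crossing event lies at distance at least $c\epsilon k^{1/4}$ from $V$, and Gaussian isoperimetry proves \eqref{boot}.

Now set $u_j=(1-2^{-j-1})u$, $k_{j+1}=k_j^2$ and $r_{j+1}=10k_jr_j$. First choose $k_0$ large in terms of $u$. Then choose $r_0$ so that $C_0k_0^2\pi(r_0,u_0)\le\frac12$ for all large $\ell$. This is possible by the result quoted above, because $f$ converges locally in law to the planar field and crossing events are closed.

By induction, \eqref{boot} gives $\pi(r_{j+1},u_{j+1})\le\exp(-k_j^{1/3})\le(2C_0k_{j+1}^2)^{-1}$ as long as $6r_{j+1}\le\ell$. If $10r_{j+1}\le r<10r_{j+2}$, we cover $B(o,2r)$ by balls of radius $r_{j+1}$ and bound the required probability by $Cr^2\exp(-k_j^{1/3})$. Since $r_{j+2}\le r_0k_j^8$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

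\emph{Area and length.} The area is $I(\phi)$ with $\phi=\mathbf 1\{f(o)\ge u\}$. For the length we follow \cite{AP} and put $\eta=((f-u)^2+|\nabla f|^2)^{1/2}$. By the divergence theorem, the length is $I(\phi)$ with
\[
\phi=-\mathbf 1\{f(o)>u\}\operatorname{div}(\nabla f/\eta)(o),\qquad|\phi|\le C\,\frac{|\nabla f(o)|+|\nabla^2f(o)|}{\eta(o)} .
\]
This is a function on $E_2$. As $1/\eta(o)\in L^p$ for all $p<3$, it converges in $L^{5/2}$ when $\ell\to\infty$. In both cases Proposition \ref{unif} applies, at any level.

\emph{Betti numbers.} We drop the sign $\pm$. For dyadic $M\ge128$ put
\[
\Phi_M=\sum_{r\le M/128}\phi_{r,M},\qquad\Delta_M=\Phi_M-\Phi_{M/2},\qquad\Phi_{64}=0 .
\]
By \eqref{approx}, we always have $|\Delta_M|\le CM^3$. We have $|\Delta_M|\le Ce^{-cM}$ unless $\psi_{M/128}\neq0$ or one of the events $G_{r,M}$, $G_{r,M/2}$ fails. Proposition \ref{arm}, applied to $f$ or to $-f$, then yields
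\begin{equation}\label{delta}
\|\Delta_M\|_{5/2}\le C\exp(-M^c)\qquad(M\le\ell^{1/10}).
\end{equation}

Take a dyadic $M_*\asymp(\log\ell)^{C'}$ with $C'$ large, and put $r_*=M_*/128$. By \eqref{approx}, \eqref{dec} and Proposition \ref{arm}, the Betti number differs from $I(\Phi_{M_*})$ by $O(1)$ in $L^2$, under both laws. Apply Proposition \ref{unif} to each $\Delta_M$ and sum over $M\le M_*$. Since $\sum_MM^C\exp(-M^c)<\infty$, the Betti number equals a constant plus $\tau_\ell h_2+\kappa_\ell h_4$, up to an error $O(\ell)$ in $L^2$, where
\[
\kappa_\ell=\sum_{M\le M_*}\kappa(\Delta_M),\qquad\tau_\ell=\sum_{M\le M_*}\tau(\Delta_M).
\]
We have $\E h_2=\E h_4=0$, and $\widehat\E h_4=O(\ell)$ by \eqref{h4} below. So we may recentre at the mean, here and for the area and length. This gives \eqref{eA1} and \eqref{eA2}.

It remains to prove convergence. Fix $M$ and let $\ell\to\infty$. The coefficients of $p_M$ converge as linear functions of $z\in E_M$, and the metric in the chart converges to the Euclidean one. A polynomial has finitely many critical values, and $u\ne0$. So on each ray of $E_M$, the level $u$ is regular for the limiting polynomial at all but finitely many points $z$. At such $z$, the matching argument shows that $\phi_{r,M}(z)$ converges. By bounded convergence, $\kappa(\Delta_M)$ and $\tau(\Delta_M)$ converge. By \eqref{kb} and \eqref{delta}, so do $\kappa_\ell$ and $\tau_\ell$. \qed

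\subsection{Proof of Corollary \ref{cor}}

The variable $h_2$ is a rescaled centred chi-square with variance $2A^2/N\sim16\pi^2\ell^3$. By Proposition \ref{key}, $\Var h_4\sim576\,\ell^2\log\ell$, and $h_4$ is asymptotically normal under $\Pp$ by \cite{MW}. Under $\Pp$, put $R=|\gamma|/\sqrt N$. Then $f/R$ has the uniform law and is independent of $R$. Since $\int_\Sp f^2=AR^2$,
\begin{equation}\label{h4}
h_4(f)=R^4\,h_4(f/R)+3A(R^2-1)^2 .
\end{equation}
The last term is $O(\ell)$ in $L^2$, and $R\to1$ in every $L^p$. So $\widehat\E h_4=O(\ell)$, and $h_4$ has the same variance asymptotics and the same limit law under $\widehat\Pp$ as under $\Pp$. The corollary now follows from Theorem \ref{A}. \qed

\subsection{Proof of Proposition \ref{const}}

Let $\F$ be the area, the length or $\chi$. Recall that $\chi$ is the sum of $\operatorname{sign}\det\nabla^2f$ over the critical points above level $u$. The Kac--Rice formula gives
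\[
\E\F(f+f_v)=A\int\Theta_\ell(P_2g^{-1}v)\,dg ,
\]
where $\Theta_\ell(z)$ is the Kac--Rice density of $f+f_z$ at $o$. This function is smooth, and it converges with all its derivatives to its planar analogue.

The $q$th Taylor term of $v\mapsto\E\F(f+f_v)$ is the kernel of $\F[q]$. So $\F[2]+\F[4]=I(\phi)$, where the kernels $k_2,k_4$ of $\phi$ are the Taylor terms of $\Theta_\ell$. Comparing Proposition \ref{unif} with \eqref{eA2}, we get $\tau=\lim\tau(\phi)$ and $\kappa=\lim\kappa(\phi)$.

Let $\xi$ be a standard complex Gaussian, and put $W=(\xi w+\bar\xi\bar w)/\sqrt2$. Then
\[
\E\Theta_\ell(\sqrt s\,W)=\Theta_\ell(0)+s\,\tau(\phi)+3s^2\kappa(\phi)+O(s^3).
\]
By the Jacobi--Anger formula, the jet of $f_W$ at $o$ converges to that of a Gaussian plane wave with unit variance and a fixed direction. Hence $\tau=\nu'(0)$ and $\kappa=\nu''(0)/6$, where $\nu(s)$ is the Kac--Rice density of a stationary planar Gaussian field with variance $\sigma^2=1+s$ and gradient covariance $\operatorname{diag}(\frac12+s,\frac12)$. The three densities are (see \cite{AT})
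\[
\int_{u/\sigma}^\infty\varphi,\qquad\frac{\varphi(u/\sigma)}{4\sqrt\pi\,\sigma}\int_0^{2\pi}\sqrt{1+2s\cos^2t}\,dt,\qquad\frac{u\sqrt{1+2s}}{4\pi\sigma^3}\,\varphi(u/\sigma).
\]
Differentiating gives the stated formulas. The relations between the constants follow from $\chi=b_0-b_1+O(1)$ and $\mathcal N=b_0+b_1+O(1)$.

Finally, let $u\to+\infty$ and consider $b_1$, which counts negative curves. The bound \eqref{delta} is uniform in $u\ge1$. So, for a dyadic $M\asymp u^{C'}$ with $C'$ large, $\kappa_\ell=\kappa(\Phi_M^-)+O(e^{-u^2})$, and likewise for $\tau_\ell$. Outside an event of probability $Ce^{-cM}$, the function $\Phi^-_M$ vanishes unless $f$ has a negative level curve in $B(o,M)$.

Such a curve encloses a local minimum, at which $f=-\Delta f\le0$. So either $|\nabla f|\ge10u$ somewhere in $B(o,M)$, or two points of this ball at distance $1/10$ satisfy $f(x)+f(x')=2u$. The variance of this sum is at most $4-c$. By the Borell--TIS inequality, both events have probability at most $M^Ce^{-(1/2+c)u^2}$. We conclude by \eqref{kb} with $p$ close to $1$. \qed

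\section{Main Result II: Proofs}\label{s:II}

In this section $u=0$, the law is $\Pp$, and $\Lambda=\log\ell$. Let $\mathcal T$ be the event that every ball of radius $10$ meets at most $C\Lambda^2$ disjoint nodal arcs of diameter at least one.

This event is overwhelming. Indeed, take $M=\lceil\Lambda^2\rceil$. On $G_{10,M}$, each such arc meeting $B(o,11)$ has a sub-arc matched with an arc of $\{p_M=0\}\cap B(o,13)$ of length at least $1/2$. By Crofton's formula, the latter set has length $O(M)$. A union bound over a net of centres finishes the argument.

\subsection{Crossings of rectangles}

Fix $\epsilon\in(0,\frac12)$. A \emph{rectangle of length $a$} is a set $[-\frac a2,\frac a2]\times[-(1-\epsilon)\frac a2,(1-\epsilon)\frac a2]$ in normal coordinates at some point. Let $Y(\mathcal R)$ be the largest number of disjoint nodal arcs in the rectangle $\mathcal R$ that join its two short sides.

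\begin{lemma}\label{rect}
Uniformly in $10/\epsilon\le a\le\ell^{0.95}$, a rectangle of length $a$ satisfies $Y(\mathcal R)\le a^{3/4}\Lambda^C$ with overwhelming probability.
\end{lemma}

The idea is that $k$ horizontal crossings cannot be turned into $k$ vertical ones without modifying the nodal set in about $k^2$ places. Gaussian transport does the job while modifying it in about $a^{3/2}$ places.

\begin{proof}
Centre $\mathcal R$ at $o$. Suppose that $\mathcal A=\{Y(\mathcal R)\ge k\}\cap\mathcal T$ has probability at least $\ell^{-K}$. It suffices to prove $k^2\le C_Ka^{3/2}\Lambda^C$, with $C$ independent of $K$. Let $\mathcal R'$ and $\mathcal A'$ be obtained by a quarter turn about $o$.

\smallskip\emph{Step 1: a coupling.} Put $J=\lceil20\log_2\ell\rceil$, $\eta_j^2=2^{-j}$ for $j<J$, and $\eta_J=\eta_{J-1}$. Write $\gamma=\sum_{j\le J}\eta_j\gamma_j$ with independent standard Gaussian vectors $\gamma_j$.

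We use Talagrand's transport inequality \cite{Ta} in the form given by its proof. The triangular (Knothe--Rosenblatt) map $T$ from a standard Gaussian measure to a measure of relative entropy $H$ satisfies $\E|T(x)-x|^2\le2H$. We apply it to the law of $(\gamma_j)_j$ conditioned on $\mathcal A$, and then on $\mathcal A'$. This gives vectors $v_j,v_j'$, depending only on $\gamma_1,\dots,\gamma_j$, such that almost surely
\[
F:=f+\sum_j\eta_jf_{v_j}\in\mathcal A,\qquad F':=f+\sum_j\eta_jf_{v'_j}\in\mathcal A',
\]
and such that $\sum_j\E(|v_j|^2+|v_j'|^2)\le4K\Lambda$.

Consider the $O(a^2)$ balls $B$ of radius $2$ centred on a maximal $1$-separated subset of $B(o,a)$. Put $\epsilon_B=\sup_B(|F-f|+|F'-f|)$, and call $B$ \emph{bad} if $\gap_B(f)\le10\epsilon_B$.

\smallskip\emph{Step 2: there are few bad balls.} If $B$ is bad, then for some $j$
\begin{equation}\label{bad}
\gap_B(f)\le\delta_{B,j}:=10J\eta_j\sup_B\big(|f_{v_j}|+|f_{v'_j}|\big).
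\end{equation}
With probability tending to one, $\delta_{B,J}\le\ell^{-9}<\gap_\Sp(f)$ for all $B$, by Lemma \ref{gap}. So we may discard $j=J$.

For $j<J$ write $f=f^{(j)}+\eta_jg_j$, where $f^{(j)}=\sum_{i\le j}\eta_if_{\gamma_i}$. The field $g_j$ has the law of $f$ and is independent of $\gamma_1,\dots,\gamma_j$. Let $\mathcal G$ be the event that $f$ and all the $g_j$ have $C^2(\Sp)$ norm at most $\Lambda$. It is overwhelming, by the Borell--TIS inequality.

Fix $j<J$ and $B$, and abbreviate $\eta=\eta_j$ and $\delta=\delta_{B,j}$. Define
\[
\mathcal S_B=\{x\in2B:\ |f^{(j)}(x)|+|\nabla f^{(j)}(x)|\le3\Lambda\eta\}.
\]
Suppose that $\delta\le\eta$ and that \eqref{bad} and $\mathcal G$ hold. Then $|f|+|\nabla f|\le2\delta$ on a disc of radius $\delta/\Lambda$, and this disc lies in $\mathcal S_B$. Given $\gamma_1,\dots,\gamma_j$, each point satisfies this inequality with probability $O((\delta/\eta)^3)$. Markov's inequality gives
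\begin{equation}\label{cond}
\Pp\big(\eqref{bad}\text{ and }\mathcal G\ \big|\ \gamma_1,\dots,\gamma_j\big)\le C\Lambda^2\Big(1+\frac{|\mathcal S_B|}{\eta^2}\Big)\frac{\delta_{B,j}}\eta .
\end{equation}
This bound is trivial when $\delta>\eta$.

We claim that $\E|\mathcal S_B|^2\le C\Lambda^4\eta^4$. The field $f^{(j)}$ has the law of $f$ times a constant in $[2^{-1/2},1]$. Let $x,x'$ be at distance $\rho\le c$, and let $\partial_\perp$ be the derivative normal to the geodesic through them. By reflection symmetry, $\partial_\perp f$ on this geodesic is independent of $f$ on the geodesic. It is a smooth stationary process of variance $1/2$, and the variance of its derivative tends to $1/8$. So $(f(x),\nabla f(x),\partial_\perp f(x'))$ has density at most $C/\rho$. Hence $\Pp(x,x'\in\mathcal S_B)\le C(\Lambda\eta)^4/\rho$. We cover $2B$ by boundedly many small discs and integrate, which proves the claim.

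Next we use the small-ball estimate \cite{So}: an eigenfunction of frequency $\lambda$ on a compact surface has at most a fraction $C\rho$ of its $L^2$ mass in a ball of radius $\rho\ge1/\lambda$. Together with elliptic estimates, it gives
\[
\sum_B\sup_Bf_v^2\le C\int_{B(o,2a)}f_v^2\le C\,\frac a\ell\int_\Sp f_v^2\le Ca|v|^2 .
\]
Sum \eqref{cond} over $B$, take expectations and apply Cauchy--Schwarz. The result is at most $\Lambda^C(a^2)^{1/2}(aK\Lambda)^{1/2}$. After summing over $j$, we find that with positive probability there are at most $C_Ka^{3/2}\Lambda^C$ bad balls and $\beta:=\gap_\Sp(f)>0$. Fix such a realization.

\smallskip\emph{Step 3: there are many bad balls.} Let $\Gamma_1,\dots,\Gamma_k$ be disjoint nodal crossings of $\mathcal R$ for $F$, and let $\Gamma'_1,\dots,\Gamma'_k$ be disjoint nodal crossings of $\mathcal R'$ for $F'$. Let $\Pi$ be the time-one map of the vector field $\nabla f/(|\nabla f|^2+\beta^2/4)^{1/2}$. It moves points by at most one. Since $\epsilon a\ge10$, each path $\Pi(\Gamma_i)$ meets each $\Gamma'_j$, say at $\Pi(x)$ with $x\in\Gamma_i$.

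Choose one of our balls $B$ containing $B(x,1)$. We claim that $B$ is bad. Otherwise $b:=\gap_B(f)>10\epsilon_B$. Along the trajectory from $x$, the function $f$ is non-decreasing and starts from $f(x)\ge-\epsilon_B$. As long as $|f|\le\epsilon_B$, we have $|\nabla f|\ge0.9b\ge\beta/2$, so $f$ increases at rate at least $0.6b>2\epsilon_B$. Hence $f(\Pi(x))>\epsilon_B$, which contradicts $F'(\Pi(x))=0$.

So every pair $(\Gamma_i,\Gamma_j')$ meets a common bad ball. Because $F,F'\in\mathcal T$, each ball serves at most $C\Lambda^4$ pairs. Therefore $k^2\le C_Ka^{3/2}\Lambda^C$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{s:tort}

Let $C_1$ be an integer such that every ball of radius $2r$ is covered by $C_1$ balls of radius $r/4$, and put $\epsilon=1/(10C_1)$. We work on the overwhelming event where $\mathcal T$ holds, and where Lemma \ref{rect} holds for all rectangles whose centre, direction and length lie in fixed $\ell^{-2}$-nets. For bounded $r$, the claim follows from $\mathcal T$. For larger $r$ we show that
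\begin{equation}\label{rec}
X(r)\le r^{3/4}\Lambda^C+X(r/4),
\end{equation}
which implies the theorem by iteration.

Use normal coordinates on the given ball of radius $2r$. Since $r\le\ell^{9/10}$, they distort distances by $o(r)$. Let $\Gamma_0$ be one of the arcs counted by $X(r)$, with a fixed orientation. We construct nested sub-arcs $\Gamma_j$, and write $v_j$ for the vector joining the endpoints of $\Gamma_j$. If the width of $\Gamma_j$ in the direction perpendicular to $v_j$ is less than $(1-3\epsilon)|v_j|$, we stop. Otherwise, we let $\Gamma_{j+1}$ be a sub-arc joining two extreme points of $\Gamma_j$ in that direction. In the latter case,
\[
|v_{j+1}|\ge(1-3\epsilon)|v_j|,\qquad|v_{j+1}-v_j|\ge(1-3\epsilon)|v_j| .
\]
Note that $(1-3\epsilon)^{C_1}\ge0.7$.

Suppose that we stop at some $j<C_1$. Then $\Gamma_j$ crosses lengthwise a rectangle of length $(1-\epsilon)|v_j|$, with a margin $c\epsilon r$ on all sides. So it crosses one of $O(1)$ rectangles from our nets, chosen in terms of the ball only. By Lemma \ref{rect}, at most $r^{3/4}\Lambda^C$ of the arcs are of this type.

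Suppose instead that we do not stop. For each $j<C_1$, the vector $v_j-v_{j+1}$ is the sum of the chords of the two pieces of $\Gamma_j\setminus\Gamma_{j+1}$. One of these pieces therefore has endpoints at distance at least $r/3$. Follow it until it first reaches distance $r/4$ from its starting point. In this way $\Gamma_0$ provides $C_1$ disjoint arcs with endpoints at distance $r/4$, each contained in one of $C_1$ fixed balls of radius $r/2$. There are at most $C_1X(r/4)$ such arcs in total. So at most $X(r/4)$ of the original arcs are of this second type, and \eqref{rec} follows. \qed

\subsection{Proof of Theorem \ref{B}}

Let $r_*$ be the largest power of two not exceeding $\ell^{9/10}$. By Theorem \ref{C} and a covering argument, with overwhelming probability
\[
L(r_*)\le C(\ell/r_*)^2\,r_*^{3/4}\Lambda^C\le\ell .
\]
For dyadic $r\le r_*$ put $M=100r+\lceil\Lambda^2\rceil$. By \eqref{approx}, $\|\psi^\pm_r-\phi^\pm_{r,M}\|_2=O(\ell^{-K})$ for every $K$. So \eqref{dec} shows that $b_0$ and $b_1$ equal $\sum_{r\le r_*}I(\phi_{r,M}^\pm)$ up to an error $O(\ell)$ in $L^2$.

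For $r\ge4$, a curve that contributes to $\psi_r^\pm$ contains an arc in $B(o,5r/4)$ with endpoints at distance $r/4$. Hence $\psi_r^\pm\le Cr^{-2}X(r/4)$, and Theorem \ref{C} gives
\[
\|\phi^\pm_{r,M}\|_2\le r^{-5/4}\Lambda^C .
\]
For $r<4$ this bound follows from \eqref{approx}.

By Proposition \ref{key}(ii), (iii) and \eqref{kb}, the projection of $I(\phi^\pm_{r,M})$ on the chaoses of order at least three has $L^2$ norm at most
\[
\Lambda^Cr^{-5/4}\min\big(\ell\,r^{3/2},\ \ell^{3/2}r^{1/2}\big)\le\ell^{9/8}\Lambda^C .
\]
The worst case is $r=\sqrt\ell$. There are $O(\Lambda)$ scales, so the same bound holds for $\sum_{q\ge3}\F[q]$.

Finally, $\F[1]=\F[2]=0$. This is the cancellation proved in \cite{G}: rotation invariance forces $\F[1]=0$ and $\F[2]\in\R h_2$, while at $u=0$ the functional $\F$ is independent of $|\gamma|$. Therefore $\Var\F\le\ell^{9/4}\Lambda^C$. \qed

\section{Appendix: Wigner matrices}

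\begin{lemma}\label{wig}
Let $1\le M\le\sqrt\ell$, $|m|,|m'|\le M$ and $D=\ell\sin\theta\ge4M$. Then:
\begin{enumerate}
\item[(a)] $|d^\ell_{mm'}(\theta)|\le CD^{-1/2}$;
\item[(b)] $d^\ell_{mm'}(\theta)=\sqrt{\frac2{\pi D}}\cos\big((\ell+\frac12)\theta-\frac\pi4+\frac\pi2(m-m')\big)+O(M^2D^{-3/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities used below are classical; see \cite[Chapter 4]{VMK}.

(a) The function $\mathsf y=(\sin\theta)^{1/2}d^\ell_{mm'}$ satisfies $\int_0^\pi\mathsf y^2=2/N$ and $\mathsf y''+U\mathsf y=0$, where
\[
U=(\ell+\tfrac12)^2-\frac{m^2+m'^2-2mm'\cos\theta-\frac14}{\sin^2\theta}.
\]
On the interval $\{D\ge4M\}$ we have $U\asymp\ell^2$ and $\int|U'|\le C\ell^2$. The energy $\mathcal E=\mathsf y^2+\mathsf y'^2/U$ satisfies $|\mathcal E'|\le\mathcal E|U'|/U$, so its values on this interval are all comparable. Testing the equation against $\mathsf y$ times a squared cutoff gives $\int_{\pi/3}^{2\pi/3}\mathsf y'^2\le C\ell^2\int_0^\pi\mathsf y^2$. Hence $\mathcal E\le C/\ell$, which proves (a).

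(b) For $m,m'\in\{0,1\}$, this is the Darboux formula for Jacobi polynomials \cite[Theorem 8.21.13]{Sz}. With $c_m=\sqrt{(\ell-m)(\ell+m+1)}=\ell+O(1)$, one has
\[
c_md^\ell_{m+1,m'}+c_{m-1}d^\ell_{m-1,m'}=\frac{2(m'-m\cos\theta)}{\sin\theta}\,d^\ell_{mm'} .
\]
By (a), this gives $d^\ell_{m+1,m'}+d^\ell_{m-1,m'}=O(MD^{-3/2})$ for $|m|<M$. The same holds in the second index, since $d^\ell_{mm'}=(-1)^{m-m'}d^\ell_{m'm}$. The main term in (b) satisfies both relations with zero right-hand side. Every entry is reached from the four initial ones in $O(M)$ steps, and the errors add up.
\end{proof}

\end{document}
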